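\documentclass{amsart}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\db}{\bar\partial}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Morse inequality on locally conformally K\"ahler manifolds]{The transcendental Morse inequality on locally conformally K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong transcendental Morse inequality, conjectured by Boucksom, Demailly, P\u aun and Peternell \cite{BDPP13}, on every compact locally conformally K\"ahler manifold. The main point is that, unless the metric is globally conformally K\"ahler, the Morse integral of every closed real $(1,1)$-form is non-positive. The proof counts exponentially small eigenvalues of almost holomorphic line bundles on the K\"ahler covering.
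\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n\geq 2$ and let $u$ be a smooth closed real $(1,1)$-form on $X$. Denote by $X(u,q)$ the set where $u$ is non-degenerate with exactly $q$ negative eigenvalues. The Morse integral of $u$ is
\[
	\cM(u)=\int_{X(u,0)\cup X(u,1)}u^n .
\]
When $u$ is the curvature of a holomorphic line bundle and $\cM(u)>0$, Demailly \cite{De85} proved that the bundle is big, with volume at least $\cM(u)$. Boucksom, Demailly, P\u aun and Peternell \cite[Conjecture 10.1(i)]{BDPP13} conjectured that integrality plays no role: if $\cM(u)>0$, then the Bott--Chern class $\{u\}$ contains a K\"ahler current and $\Vol\{u\}\geq\cM(u)$.

On K\"ahler manifolds much is known. The weak form of the conjecture, for a difference of two nef classes, was proved by Tosatti \cite{To26}, after the works of Popovici \cite{Po16} and Witt Nystr\"om \cite{WN19}. Recently, Liu, Ma, Marinescu and Qin \cite{LMMQ} obtained the strong form for projective manifolds and K\"ahler threefolds. They also obtained it on the whole Fujiki class, assuming a non-vanishing hypothesis for the canonical bundle.

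On the other hand, the conjecture is stated for all compact complex manifolds, where it would be a criterion for membership in the Fujiki class. The results above presuppose this membership. Without it two difficulties appear. A transcendental class need not be a limit of rational $(1,1)$-classes. Moreover, Monge--Amp\`ere masses need not be bounded, as Xia and Zhang \cite{XZ26} showed on the Hopf threefold.

A Hermitian metric $\omega$ is {\em locally conformally K\"ahler} (LCK) if $d\omega=\theta\wedge\omega$ for a closed $1$-form $\theta$. It is {\em strict} if $\theta$ is not exact. Otherwise a conformal multiple of $\omega$ is K\"ahler. Hopf manifolds, Vaisman manifolds, and many Kato and Oeljeklaus--Toma manifolds carry strict LCK metrics (see \cite{OV24}). Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a compact complex manifold of dimension $n\geq2$ with a strict LCK metric. Then $\cM(u)\leq 0$ for every smooth closed real $(1,1)$-form $u$ on $X$.
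\end{theorem}

The part of the proof which produces sections also works for K\"ahler metrics, with no hypothesis on the canonical bundle. Thus we get the conjecture on the whole LCK class.

\begin{theorem}\label{conj}
Let $(X,\omega)$ be a compact LCK manifold of dimension $n\geq 2$ and let $u$ be a smooth closed real $(1,1)$-form with $\cM(u)>0$. Then $\omega$ is conformal to a K\"ahler metric, $\{u\}$ contains a K\"ahler current, and $\Vol\{u\}\geq\cM(u)$.
\end{theorem}

\begin{remark}
We do not prove the conjecture for arbitrary compact complex manifolds. The K\"ahler metric on a covering of $X$ is used in an essential way.
\end{remark}

Let us describe the proof. Following Laeng \cite{La02} and Demailly \cite{De10} we use line bundles $L_k$ whose curvature is close to $ku$. Their $\db$-operators are not integrable. It is an idea of \cite{LMMQ} that this is harmless if the $(0,2)$-curvature can be concentrated near a divisor. We replace the divisor by the complement of a Stein open set, which has small capacity in a large piece of the K\"ahler covering. (Currents with pluripolar support were related to the Morse inequality by McCleerey \cite{Mc21}.) If $\cM(u)>0$, this gives, for every $d$, a positive density of eigenvalues below $e^{-2kd}$. Next we twist by a real power of the flat bundle defined by $\theta$. A convexity property of determinants shows that this density is $O(1/d)$, which is a contradiction. The last step is modelled on the semicontinuity of cohomology with coefficients in flat bundles, familiar from Novikov theory. The use of large pieces of an abelian covering is the usual F{\o}lner approximation (cf. \cite{DM98}).

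\bigskip

The paper is organised as follows. Section~\ref{S1} collects the spectral estimates. In Section~\ref{S2} we construct the Stein open sets, and in Section~\ref{S3} we apply this to the K\"ahler covering. Section~\ref{S4} contains the two eigenvalue bounds and the proofs of the theorems. Section~\ref{S5} gives applications.

\section{Spectral estimates for almost holomorphic line bundles}\label{S1}

We normalise $dd^c=\frac{i}{\pi}\partial\db$ and write $\sigma_\varphi=\sigma+dd^c\varphi$. Let $(Y,\omega)$ be a Hermitian manifold, not necessarily compact, and let $\sigma$ be a smooth closed real $(1,1)$-form on $Y$. For a Borel set $A$ put
\[
	I_q(\sigma;A)=\int_{A\cap Y(\sigma,q)}|\sigma^n| .
\]

\begin{definition}
Let $U\Subset Y$ be open. A sequence $L_k$ of smooth Hermitian line bundles with unitary connections near $\overline U$ is {\em adapted to $\sigma$} if its Chern forms are $k\sigma+\beta_k$, with $\beta_k$ bounded in $C^\infty$.
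\end{definition}

We denote by $\db$ the $(0,1)$-part of the connection, so that $\db^2=-2\pi i\beta_k^{0,2}$. For a smooth real function $\Phi$ we write $\|s\|_\Phi=\|e^{-k\Phi}s\|_{L^2}$. If we multiply the norm of $L_k$ by $e^{-k\Phi}$ and keep $\db$, we get a sequence adapted to $\sigma_\Phi$. On a coordinate ball where $\sigma=dd^c\varphi$, the Poincar\'e lemma gives smooth frames $e_k$ with
\begin{equation}\label{frame}
	|e_k|=e^{-k\varphi},\qquad \db e_k=a_k\otimes e_k,\qquad a_k \mbox{ bounded in } C^\infty .
\end{equation}

\begin{lemma}\label{bundles}
Let $U\Subset Y$ be open, let $W\Subset Y$ be a Stein open set and let $K\subset W$ be compact. There is a sequence $L_k$ near $\overline U\cup\overline W$, adapted to $\sigma$, such that $\beta_k^{0,2}=0$ on a fixed neighbourhood of $K$.
\end{lemma}

\begin{proof}
Take a smoothly bounded relatively compact open set $U_1\supset\overline U\cup\overline W$. Choose closed real forms $\xi_1,\dots,\xi_p$ on $U_1$ whose classes are integral and span $H^2(U_1,\bR)$. Since $W$ is Stein, $\xi_i^{0,2}=\db c_i$ on $W$. Let $\kappa\in C_c^\infty(W)$ be equal to $1$ near $K$. Replacing $\xi_i$ by $\xi_i-d(\kappa c_i+\kappa\bar c_i)$, we may assume that $\xi_i^{0,2}=0$ near $K$. If $\sigma$ is cohomologous to $\sum\lambda_i\xi_i$, put $\beta_k=-\sum(k\lambda_i-\lfloor k\lambda_i\rfloor)\xi_i$. Then $k\sigma+\beta_k$ has an integral class, so it is a Chern form.
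\end{proof}

For $\mu>0$ let $N_k^q(U,\mu)$ be the largest dimension of a space of $L_k$-valued $(0,q)$-forms in $H^1_0(U)$ on which
\[
	\|\db v\|^2+\|\db^*v\|^2\leq\mu k\|v\|^2 .
\]

\begin{proposition}[Demailly]\label{spec}
If $L_k$ is adapted to $\sigma$, then
\[
	\lim_{\mu\to0}\limsup_{k\to\infty}\frac{n!}{k^n}N_k^q(U,\mu)\leq I_q(\sigma;\overline U),
	\qquad
	\liminf_{k\to\infty}\frac{n!}{k^n}N_k^0(U,\mu)\geq I_0(\sigma;U),
\]
the second inequality for every $\mu>0$.
\end{proposition}

\begin{proof}
For powers of a holomorphic line bundle this is the asymptotic formula for Dirichlet eigenvalues in \cite[\S2--3]{De85}. By \eqref{frame}, on a ball our operators differ from those of the trivial bundle with weight $k\varphi$ by bounded terms of order zero. This only multiplies $\mu$ by a constant when $k$ is large, so the statement holds for open subsets of balls. The lower bound follows by using disjoint subsets of $U$. For the upper bound, cover $\overline U$ by such subsets with overlaps of small measure. Take a subordinate partition $\sum\chi_i^2=1$ and apply the min-max principle to the isometry $v\mapsto(\chi_iv)_i$.
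\end{proof}

\begin{lemma}\label{gap}
Suppose that $L_k$ is adapted to $\sigma$, and that $\sigma_\Phi$ has negative trace on $\overline U$ with respect to some Hermitian metric. Then for $k$ large,
\[
	\|s\|_\Phi\leq\|\db s\|_\Phi \quad\mbox{for all } s\in H^1_0(U,L_k).
\]
\end{lemma}

\begin{proof}
Use that metric and the weight $\Phi$. Let $\nabla'$ be the $(1,0)$-part of the corresponding connection. Integration by parts gives, for some $c>0$,
\[
	ck\|s\|^2+\|\nabla's\|^2\leq\|\db s\|^2+C\|s\|\big(\|s\|+\|\nabla's\|+\|\db s\|\big),
\]
where the last term accounts for the torsion and for $\beta_k$. Hence $k\|s\|^2\leq C\|\db s\|^2$ for $k$ large. Changing the Hermitian metric changes only $C$.
\end{proof}

\section{Stein open sets in K\"ahler manifolds}\label{S2}

In this section $(Y,\Omega)$ is a K\"ahler manifold. We approximate a potential by one which exceeds a given lower barrier only inside a Stein open set. Approximation by logarithms of holomorphic sections is classical (see e.g. \cite{DS95}). The point here is that the barrier can be lowered repeatedly, one ball at a time.

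\begin{proposition}\label{stein}
Let $f\leq g$ be smooth functions with $\Omega_f>0$ and $\Omega_g>0$, such that $g-f$ has compact support. For every $\delta>0$ and every finite set $P\subset Y$ there exist a Stein open set $W\Subset Y$ and a smooth function $\psi$ with $\Omega_\psi>0$ such that
\begin{enumerate}
\item[(i)] $\psi\leq g+\delta$ on $Y$ and $\psi\geq g-\delta$ on $P$;
\item[(ii)] $\{\psi\geq f+\delta\}$ is a compact subset of $W$.
\end{enumerate}
\end{proposition}

Fix $g$, and call $f$ {\em admissible} if the conclusion holds for all $\delta$ and $P$. The function $f=g$ is admissible: take $\psi=g$.

\begin{lemma}\label{step}
Let $f$ be admissible. Let $\chi\geq0$ be smooth and supported in a ball $B_0$ which is relatively compact in a coordinate ball $B\Subset Y$. If $f'=f-\chi$ satisfies $\Omega_{f'}>0$, then $f'$ is admissible.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{stein} assuming Lemma~\ref{step}]
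Write $g-f=\sum_{i=1}^p\chi_i$, where each $\chi_i\geq0$ is supported in such a ball. Starting from $g$, subtract $\chi_1/N,\dots,\chi_p/N$ in turn, and repeat this $N$ times. Every intermediate function is within $O(1/N)$, in the $C^2$ norm, of a convex combination of $f$ and $g$. For $N$ large it is therefore strictly $\Omega$-psh, and the lemma applies at each step.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{step}]
Choose balls $B_0\Subset B_1\Subset B_2\Subset B_3\Subset B_4\Subset B$. After shrinking $B$, write $\Omega=dd^c\varphi$ near $\overline B$. Let $0<\delta<1$, and let $W,\psi$ be given by the admissibility of $f$. We may assume that $P\subset W$. Indeed, we can replace $W$ by a large sublevel set of a strictly psh exhaustion and add small disjoint balls around the missing points. Choose Stein sets $W_0\Subset W_1\Subset W$ with $W_0\supset P\cup\{\psi\geq f+\delta\}$.

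\medskip
{\em Step 1. A section on $W_1$.} By Lemma~\ref{bundles} there is a sequence $L_m$ near $\overline W\cup\overline B$, adapted to $\Omega$, which is holomorphic on $W_1$. On $W_1\cap B$ the forms $a_m$ in \eqref{frame} are $\db$-closed. Solving $\db b_m=a_m$ on this Stein set, we get holomorphic frames $e^{-b_m}e_m$, with $b_m$ bounded on compact subsets independently of $m$. The same applies on small balls around the points of $P$.

Near each $x\in P$ take a constant multiple of such a frame, of norm $e^{m\psi(x)}$ at $x$. Cut it off in a ball on which the local potential of $\Omega_\psi$ oscillates by less than $\delta/4$. Since $\Omega_\psi>0$, for $m$ large we can correct the sum of these sections by H\"ormander's theorem on $W_1$, using the weight $m\psi$ and fixed logarithmic poles at $P$. We get a holomorphic section $F$ with $\|F\|_\psi\leq Ce^{m\delta/4}$ and unchanged values on $P$. By the mean value inequality, for $m$ large the function $\ell=\frac1m\log|F|$ satisfies
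\[
	\ell\leq\psi+\delta \ \mbox{ on } \overline W_0,\qquad \ell=\psi \ \mbox{ on } P .
\]
In particular $\ell\leq f+2\delta$ near $\partial W_0$ in $W_0$. We set $\ell=-\infty$ outside $W_0$.

\medskip
{\em Step 2. Extension to the ball.} Write $F=G_0e^{-b_m}e_m$ on $W_1\cap B$. Let $\kappa\in C_c^\infty(W_0)$, $0\leq\kappa\leq1$, be equal to $1$ near $P\cup\{\psi\geq f+\delta\}$. On $B_4$ we have $|G_0\db\kappa|\leq Ce^{m(\varphi+f+2\delta)}$. Solve $\db w=G_0\db\kappa$ on $B_4$ with the strictly psh weight $m(\varphi+f)$ and logarithmic poles at $P\cap B_4$. Then $w=0$ on $P\cap B_4$. The interior estimate for $\db$ on small balls gives $|w|\leq e^{m(\varphi+f+3\delta)}$ on $B_3$ for $m$ large. The function $G=\kappa G_0-w$ is holomorphic on $B_4$. Put $\ell_B=\frac1m\log|G|-\varphi$. Then $\ell_B=\ell+O(1/m)$ on $P\cap B_3$, and
\begin{equation}\label{agree}
	\big|\max(\ell,f+4\delta)-\max(\ell_B,f+4\delta)\big|\leq C/m\quad\mbox{on } B_3 .
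\end{equation}
Indeed, where $\ell\geq f+\frac72\delta$ we have $\kappa=1$ and $w/G_0$ is exponentially small. Elsewhere both $\ell$ and $\ell_B$ are less than $f+4\delta$. By the Poincar\'e--Lelong formula,
\begin{equation}\label{PL}
	\Omega+dd^c\ell=\tfrac1m[F=0]-\tfrac1m\beta_m \ \mbox{ on } W_0,\qquad
	\Omega+dd^c\ell_B=\tfrac1m[G=0] \ \mbox{ on } B_4 .
\end{equation}
(A function which is identically $-\infty$ on a component plays no role below.)

\medskip
{\em Step 3. Gluing.} Let $\tau:Y\to[-1,1]$ be smooth, equal to $1$ on $B_1$ and to $-1$ outside $B_2$. Take $0<\varepsilon<\delta/4$ small. Then take $m$ so large that $|\beta_m|/m$ and the right hand side of \eqref{agree} are less than $\varepsilon$. Define
\[
\begin{array}{lll}
	\ell^+=\ell_B+\varepsilon, & \ell^-=\ell_B-\varepsilon & \mbox{on } B_1,\\
	\ell^+=\max(\ell,\ell_B+\varepsilon\tau),\quad & \ell^-=\min(\ell,\ell_B-\varepsilon\tau)\quad & \mbox{on } B_3\setminus\overline B_0,\\
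	\ell^+=\ell, & \ell^-=\ell & \mbox{on } Y\setminus\overline B_2 .
\end{array}
\]
On the overlaps $f'=f$. Hence, by \eqref{agree}, the functions $\lambda^\pm=\max(\ell^\pm,f'+5\delta)$ are well defined and continuous on $Y$. They equal $f'+5\delta$ outside a compact set, and $0\leq\lambda^+-\lambda^-\leq3\varepsilon$.

Put $W'=\{\lambda^->f'+6\delta\}$ and $\rho=f'+6\delta-\lambda^-$. On $W'$ the sections which enter the definition of $\ell^-$ do not vanish. So, by \eqref{PL}, $\rho$ is locally a maximum of smooth functions whose $dd^c$ is at least $\Omega_{f'}-C\varepsilon\Omega$, with $C$ independent of $\varepsilon$ and $m$. For $\varepsilon$ small, $-\log(-\rho)$ is thus a continuous strictly psh exhaustion of $W'$. By the theorems of Richberg \cite{Ri68} and Grauert, $W'$ is Stein.

Again by \eqref{PL}, $\Omega+dd^c\lambda^+\geq-C\varepsilon\Omega$. Hence $\psi'=(1-\delta)\lambda^++\delta f'$ is strictly $\Omega$-psh for $\varepsilon$ small. We have
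\[
	\psi'\leq g+5\delta \ \mbox{ on } Y,\qquad \psi'\geq g-2\delta-\delta\sup(g-f') \ \mbox{ on } P,
\]
and $\{\psi'\geq f'+7\delta\}$ lies in $\{\lambda^-\geq f'+7\delta-3\varepsilon\}$, a compact subset of $W'$. Finally, we smooth $\psi'$ by Richberg's theorem with an error less than $\delta$. Since $\delta$ is arbitrary, $f'$ is admissible.
\end{proof}

\section{The K\"ahler covering}\label{S3}

Let $(X,\omega)$ be a compact strict LCK manifold with Lee form $\theta$. Let $Y\to X$ be the smallest covering on which $\theta$ is exact. Its deck group is $\Gamma\simeq\bZ^b$, $b\geq1$. Forms on $X$ are identified with invariant forms on $Y$. Write $\theta=-dj$ on $Y$. Then $e^j\omega$ is a K\"ahler form.

Complete $j$, by primitives of closed $1$-forms on $X$, to a proper map
\[
	(j,y):Y\to\bR\times\bR^{b-1}
\]
under which $\Gamma$ acts by a lattice of translations. All derivatives of positive order of this map are bounded with respect to $\omega$. For $a,R$ large consider the {\em box}
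\[
	Q=Q(a,R)=\{|j|<a,\ |y|<R\}\Subset Y .
\]
Let $\nu$ be the Euclidean volume of the corresponding subset of $\bR^b$, divided by the covolume of $\Gamma$. It is a constant multiple of $aR^{b-1}$. Up to an error $O(\nu/a+\nu/R)$, it is the number of fundamental domains contained in $Q$, and also the number of those which meet a fixed-size neighbourhood of $Q$.

The K\"ahler form degenerates as $j\to-\infty$, so we cannot simply cut off potentials there. However, since $n\geq2$, a slow cut-off has small Monge--Amp\`ere mass. This is used in the next lemma.

\begin{lemma}\label{deep}
Fix $a$ and $T\geq1$, and put $\Omega=e^{j-a}\omega$. For every sufficiently large $R$ there is a smooth function $g$ on $Y$ such that $\Omega_g>0$, $-T\leq g\leq1$, $g=-T$ outside a compact set, and
\[
	\int_Q|g|\,\omega^n\leq C\nu,
\]
where $C$ does not depend on $a,T,R$.
\end{lemma}

\begin{proof}
Let $\varrho:\bR\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $R\geq N\geq a$ put $\sigma=\Omega/2$ and
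\[
	h=-T+T\varrho(j/N)\varrho(|y|/R).
\]
Then $h=0$ on $Q$. Moreover $|dd^ch|_\omega\leq CT/N$ everywhere, and $|dd^ch|_\omega\leq CT/R$ on $\{|j|\leq N\}$. Take $N$ large in terms of $a,T$, and $R$ large in terms of $N$. Then $\sigma_h\geq0$ outside the set
\[
	Z=\{-2N\leq j\leq-N,\ |y|\leq2R\},
\]
and $|\sigma_h|_\omega\leq CT/N$ on $Z$. Therefore
\begin{equation}\label{Zmass}
	\int_Z|\sigma_h^n|\leq CT^nN^{1-n}R^{b-1}.
\end{equation}

Let $p$ be the largest $\sigma$-psh function on $Y$ below $h$. Then $-T\leq p\leq h$, so $p=h=-T$ outside a compact set. By balayage \cite{BT82}, $\sigma_p^n$ is carried by the contact set $D=\{p=h\}$. We also have the standard bound $\sigma_p^n\leq\sigma_h^n$ on $D$. To see it, let $x\in D$, so that $\sigma_h(x)\geq0$. Let $q$ be smooth and psh near $x$ with $dd^cq\geq\sigma_h$. The psh function $p-h+q$ is at most $q$, with equality on $D$. Hence $\sigma_p^n\leq(dd^c(p-h+q))^n\leq(dd^cq)^n$ on $D$, and $dd^cq(x)$ can be taken arbitrarily close to $\sigma_h(x)$.

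By the Stokes theorem the compactly supported measure $\sigma_p^n-\sigma_h^n$ has total mass zero. Thus $\int_{Y\setminus D}\sigma_h^n\leq0$, and so
\[
	\int_{Q\setminus D}\sigma^n\leq\int_Z|\sigma_h^n| .
\]
On $Q$ we have $\sigma\geq\frac12e^{-2a}\omega$, and $p=0$ on $Q\cap D$. Hence \eqref{Zmass} gives
\[
	\int_Q|p|\,\omega^n\leq Ce^{2an}T^{n+1}N^{1-n}R^{b-1}\leq\nu ,
\]
provided that $N$ is large enough in terms of $a$ and $T$.

It remains to regularise. As $p$ is bounded, on any relatively compact open set it is a decreasing limit of smooth strictly $\Omega$-psh functions $p_i$ \cite[Theorem 2]{BK07}. Take this set to contain $\supp(h+T)$. The convergence is uniform on compact sets disjoint from that support. For $i$ large, a regularised maximum of $p_i-\frac12$ and $-T$, extended by $-T$, is the required function.
\end{proof}

To treat a compact K\"ahler manifold $(X,\omega)$ at the same time, we put in that case $Y=Q=X$, $\Omega=\omega$, $\nu=1$, and we omit the terms $1/a$ and $1/R$.

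\begin{corollary}\label{psi}
Fix $a$ and $T\geq1$. For every sufficiently large $R$ there exist a Stein open set $W\Subset Y$ and a smooth function $\psi\leq2$ on $Y$ such that $\{\psi\geq1-T\}$ is a compact subset of $W$, and
\[
	dd^c\psi\geq-\omega \ \mbox{ on } Q,\qquad \int_Q|\psi|\,\omega^n\leq C\nu,
\]
with $C$ independent of $a,T,R$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{stein} with $f=-T$ and with $g$ from Lemma~\ref{deep} ($g=0$ in the K\"ahler case). Note that $\Omega\leq\omega$ on $Q$. Only the integral bound needs a proof. Take for $P$ a maximal $r$-separated subset of $\overline Q$. The function $g+\delta-\psi$ is non-negative and is at most $2\delta$ on $P$. Its $dd^c$ is at most $\Omega_g$, independently of $r$ and $\delta$. By the mean value inequality on balls of radius comparable to $r$ centred on $P$, its integral over $Q$ tends to zero with $r$ and $\delta$.
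\end{proof}

The second property of strict LCK metrics which we need is of a different nature. The first half of its proof is Vaisman's argument \cite{Va80}.

\begin{lemma}\label{weight}
Let $\omega$ be strict and let $u$ be a smooth closed real $(1,1)$-form on $X$. There exist $t\in\bR$ and $v\in C^\infty(X,\bR)$ such that, for $\Phi=tj+v$, the form $u+dd^c\Phi$ has negative trace with respect to some Hermitian metric on $X$.
\end{lemma}

\begin{proof}
The form $\gamma=dd^cj$ is invariant. Suppose that it is $dd^c$-exact on $X$. After a conformal change of $\omega$ we may assume that $j$ is pluriharmonic. As $e^{(n-1)j}\omega^{n-1}$ is closed,
\[
	dd^c\omega^{n-1}=(n-1)^2\,dj\wedge d^cj\wedge\omega^{n-1}.
\]
Integrating over $X$ we get $dj=0$, which contradicts strictness.

By Lamari's lemma \cite[Lemme 3.3]{Lam99}, a real $(1,1)$-form with non-negative degree for all Gauduchon metrics becomes a positive current after adding $dd^c$ of a distribution. If all the degrees of $\gamma$ were zero, this current would vanish and $\gamma$ would be $dd^c$-exact. So there is a Gauduchon metric $\omega_0$ with $\int_X\gamma\wedge\omega_0^{n-1}\neq0$. Choose $t$ with $\int_X(u+t\gamma)\wedge\omega_0^{n-1}<0$. Since $dd^c\omega_0^{n-1}=0$, the linear equation
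\[
	(u+t\gamma+dd^cv)\wedge\omega_0^{n-1}=-c\,\omega_0^n
\]
has a smooth solution for a suitable $c>0$.
\end{proof}

\section{Exponentially small eigenvalues}\label{S4}

Fix the form $u$ on $X$. Let $Q$ be a box and let $L_k$ be a sequence near $\overline Q$ adapted to $u$. Denote by $\Delta=\db^*\db$ the Dirichlet Laplacian on sections of $L_k$ over $Q$. For $d\geq1$ let $V_k(d)$ be the span of its eigensections with eigenvalues at most $e^{-2kd}$. Thus
\begin{equation}\label{Vk}
	\|\db s\|\leq e^{-kd}\|s\|\quad\mbox{for } s\in V_k(d).
\end{equation}
We first bound the dimension of this space from below.

\begin{proposition}\label{lower}
Let $\omega$ be K\"ahler or strict LCK, and let $d\geq1$, $\varepsilon>0$. There is a box $Q$, with $a$ and $R$ as large as we wish, such that on any open set $U$ with $\overline Q\subset U\Subset Y$ there is a sequence $L_k$ adapted to $u$ with
\[
	\liminf_{k\to\infty}\frac{n!}{k^n}\dim V_k(d)\geq(\cM(u)-\varepsilon)\,\nu .
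\]
\end{proposition}

\begin{proof}
Constants $C_d$ below may depend on $d$, but not on $a,T,R$. Let $T\geq2d+10$ and $\eta=(2d+10)/T$. Take $\psi,W$ from Corollary~\ref{psi}. By Lemma~\ref{bundles} there is a sequence $L_k$ on $U$, adapted to $u$, with $\beta_k^{0,2}=0$ on $\{\psi\geq1-T\}$.

\begin{claim}\label{H}
There is a smooth function $H\geq0$ on $Y$ which vanishes near $\partial Q$ and on $\{\psi\leq1-T\}$, such that
\[
	I_0\big(u_H;\overline Q\cap\{H\leq d+2\}\big)\leq C_d\Big(\frac1a+\frac1R+\eta\Big)\nu .
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{H}]
Cover $Y$ by the translates of finitely many coordinate balls. Put $Q'=Q(a-c,R-c)$, where the constant $c$ is so large that the doubles of all balls meeting $Q'$ lie in $Q$. Let $\varrho\in C_c^\infty(Q)$, $0\leq\varrho\leq1$, be equal to $1$ on $Q'$, with $C^2$ norm bounded independently of $a,R$. (In the K\"ahler case $Q'=X$ and $\varrho=1$.) Let $\vartheta$ be a smooth convex function with $\vartheta(t)=0$ for $t\leq0$ and $\vartheta(t)=t-1$ for $t\geq2$. Put
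\[
	H=\vartheta\big((d+4)(2\varrho-1)+\eta\psi\big).
\]
This function vanishes where $\varrho=0$ and where $\psi\leq1-T$. It satisfies $0\leq H\leq d+5$ and $dd^cH\geq-C_d\omega$. On $Q'\cap\{\eta\psi>-1\}$ we have $H>d+2$. Let $\mathfrak m=(C_d\omega+dd^cH)^n$, with $C_d$ so large that $u\leq C_d\omega$ too. The integral in question is at most
\[
	\mathfrak m(\overline Q\setminus Q')+\eta\int_{Q'}|\psi|\,d\mathfrak m .
\]
We use the Chern--Levine--Nirenberg inequalities \cite[Chap.~III, \S3]{De-book}. They give $\mathfrak m(B)\leq C_d$ for each ball $B$ of the covering, and $\int_B|\psi|\,d\mathfrak m\leq C_d\int_{2B}(1+|\psi|)\,\omega^n$ if $2B\subset Q$. Summing over the balls we get the claim.
\end{proof}

Choose successively $a$, $T$ and $R$ so large that the bound in the claim is at most $\varepsilon\nu/4$, and
\[
	I_0(u;Q)-I_1(u;\overline Q)\geq(\cM(u)-\varepsilon/4)\,\nu .
\]
From now on constants may depend on all these choices. Let $A$ be large and $0<\mu<1/(100A)$. Let $E$ be the span of the eigensections of $\Delta$ with eigenvalues in $(e^{-2kd},\mu k]$. For $k$ large,
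\begin{equation}\label{count}
	\dim V_k(d)=N_k^0(Q,\mu)-\dim E .
\end{equation}
For $s\in E$ we have
\begin{equation}\label{E}
	\|s\|\leq e^{kd}\|\db s\|,\qquad \|\Delta s\|^2\leq\mu k\|\db s\|^2 .
\end{equation}
Diagonalise the form $\|s\|_H^2$ with respect to $\|\db s\|^2$. This splits $E=E'\oplus E''$, with
\[
	\|s\|_H^2\geq\frac Ak\|\db s\|^2 \ \mbox{ on } E',\qquad
	\|s\|_H^2\leq\frac Ak\|\db s\|^2 \ \mbox{ on } E'' .
\]

{\em The space $E'$.} Let $\zeta$ be a cut-off function equal to $1$ near $\overline Q\cap\{H\leq d+1\}$ and supported in $\{H<d+2\}$. By \eqref{E}, the $H$-weighted norm of $s\in E$ on $\{H\geq d+1\}$ is at most $e^{-k}\|\db s\|$. Since $H\geq0$, it follows for $k$ large that $s\mapsto\zeta s$ is injective on $E'$ and
\[
	\|\db(\zeta s)\|_H^2\leq\frac{2k}{A}\|\zeta s\|_H^2,\qquad s\in E' .
\]
Apply Proposition~\ref{spec} to $u_H$ on $Q\cap\{H<d+2\}$. By Claim~\ref{H} we can fix $A$ so that
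\begin{equation}\label{E1}
	\limsup_{k\to\infty} \frac{n!}{k^n}\dim E'\leq\varepsilon\nu/2 .
\end{equation}

{\em The space $E''$.} Let $s\in E''$ and $v=\db s$. The $L^2$ norm of $s$ on $\{H=0\}$ is at most $\sqrt{A/k}\,\|v\|$. Since $\beta_k^{0,2}$ vanishes outside this set, we get, using also \eqref{E},
\[
	\|\db v\|^2+\|\db^*v\|^2\leq(CA/k+\mu k)\|v\|^2 .
\]
We still have to cut off $v$ near $\partial Q$. Let $0\leq\kappa\leq1$ be smooth, equal to $1$ near $\partial Q$ and supported in $\{H=0\}$. As $\kappa^2s\in H^1_0(Q)$,
\[
	\|\kappa v\|^2=\langle\Delta s,\kappa^2s\rangle-2\langle\kappa v,s\,\db\kappa\rangle
	\leq\big(\sqrt{\mu A}+C\sqrt{A/k}\,\big)\|v\|^2\leq\tfrac14\|v\|^2
\]
for $k$ large. Hence $v'=(1-\kappa)v$ has compact support in $Q$ and $\|v'\|\geq\|v\|/2$. For $k$ large it satisfies $\|\db v'\|^2+\|\db^*v'\|^2\leq9\mu k\|v'\|^2$. The map $s\mapsto v'$ is injective, so $\dim E''\leq N_k^1(Q,9\mu)$. By Proposition~\ref{spec} we can fix $\mu$ so that
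\begin{equation}\label{E2}
	\limsup_{k\to\infty} \frac{n!}{k^n}\dim E''\leq I_1(u;\overline Q)+\varepsilon\nu/4 .
\end{equation}
The proposition follows from \eqref{count}, \eqref{E1}, \eqref{E2} and the lower bound in Proposition~\ref{spec}.
\end{proof}

The next estimate goes in the opposite direction. It uses no information on $\beta_k^{0,2}$ apart from boundedness.

\begin{proposition}\label{upper}
Let $\omega$ be strict. There is a constant $C_*=C_*(X,\omega,u)$ with the following property. For every large box $Q$ there is an open set $U$, $\overline Q\subset U\Subset Y$, such that for every sequence $L_k$ on $U$ adapted to $u$ and every $d\geq1$,
\[
	\limsup_{k\to\infty}\frac{n!}{k^n}\dim V_k(d)\leq\frac{C_*}{d}\,\nu .
\]
\end{proposition}

\begin{proof}
In this proof the constants $C,C_0,C_1$ are independent of $Q$, $d$, $k$ and of the sequence $L_k$. The integer $k$ is large in terms of all the data.

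Let $\Phi$ be the weight from Lemma~\ref{weight}. Take a $\Gamma$-invariant, locally finite covering of $Y$ by coordinate balls $B_c$, with an invariant subordinate partition of unity $\chi_c$. Keep only the $O(\nu)$ indices $c$ for which $B_c$ meets $\overline Q$, and let $U$ be the union of these balls. Since $d\Phi$ is invariant, the oscillation of $\Phi$ on each ball is at most a constant $C_0$. Put $\Lambda=2C_0+1$.

\medskip
{\em Step 1. Reduction to finite dimensions.} Choose, invariantly, $\hat\chi_c\in C_c^\infty(B_c)$ equal to $1$ near $\supp\chi_c$. Choose also smooth functions $0\leq b_c\leq\Lambda$, with $b_c=0$ on $\supp\chi_c$ and $b_c=\Lambda$ on $\supp d\hat\chi_c$. Let $\Delta_c$ be the Dirichlet Laplacian on $B_c$ for the norm $\|\cdot\|_{b_c}$. Let $P_c$ be its spectral projector for $[0,1]$, with range $F_c$. By Proposition~\ref{spec}, $\dim F_c\leq Ck^n$. The operator $G_c=\Delta_c^{-1}(1-P_c)\db^*$ satisfies
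\[
	\|G_cw\|_{b_c}\leq\|w\|_{b_c},\qquad \|\db G_cw\|_{b_c}\leq\|w\|_{b_c},
\]
and $P_c+G_c\db$ is the identity on $H^1_0(B_c)$. Apply this identity to $\hat\chi_cs$, multiply by $\chi_c$ and sum over $c$. For $s\in H^1_0(Q)$ we obtain
\begin{equation}\label{param}
	s=J\Pi s+G\db s+Ss,
\end{equation}
where $F=\bigoplus F_c$ and
\[
	\Pi s=\big(P_c(\hat\chi_cs)\big)_c\in F,\qquad Jx=\sum\chi_cx_c \ \mbox{ for } x=(x_c)\in F,
\]
\[
	Gw=\sum\chi_cG_c(\hat\chi_cw),\qquad Ss=\sum\chi_cG_c(s\,\db\hat\chi_c).
\]
The dimension $r$ of $F$ is at most $Ck^n\nu$.

For $0\leq\lambda\leq2$ we give $H^1_0(U)$ the norm $\|s\|_{\lambda\Phi}+\|\db s\|_{\lambda\Phi}$. We give $F$ the Hermitian norm
\[
	|x|_\lambda^2=\sum e^{-2k\lambda\Phi_c}\|x_c\|_{b_c}^2,
\]
where $\Phi_c$ is the value of $\Phi$ at the centre of $B_c$. The balls have bounded overlap. Hence the operators
\[
	\Pi:L^2\to F,\qquad J:F\to H^1_0(U),\qquad G:L^2\to H^1_0(U)
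\]
have norms at most $Ce^{\lambda C_0k}$, when $L^2$ carries the weight $\lambda\Phi$. Since $b_c=\Lambda$ on $\supp\db\hat\chi_c$, the norm of $S$ on $H^1_0(U)$ is at most $Ce^{(\lambda C_0-\Lambda)k}\leq\frac12$. Therefore
\[
	\Psi=(1-S)^{-1}J:F\to H^1_0(U)
\]
is well defined, is independent of $\lambda$, and has norm at most $Ce^{\lambda C_0k}$.

\medskip
{\em Step 2. A family of Hermitian forms.} For $x\in F$ put
\[
	q_\lambda(x)=|x-\Pi\Psi x|_\lambda^2+\|\db\Psi x\|_{\lambda\Phi}^2 .
\]
We claim that
\begin{equation}\label{qbounds}
	q_\lambda(x)\leq e^{C_1k}|x|_\lambda^2\quad(0\leq\lambda\leq2),\qquad q_1(x)\geq e^{-C_1k}|x|_1^2 .
\end{equation}
The first inequality follows from Step 1. For the second one, Lemma~\ref{gap} gives
\[
	|x|_1\leq|x-\Pi\Psi x|_1+Ce^{C_0k}\|\Psi x\|_\Phi
	\leq|x-\Pi\Psi x|_1+Ce^{C_0k}\|\db\Psi x\|_\Phi .
\]

Now let $s\in V_k(d)$ and $x=\Pi s$. By \eqref{param}, $s=\Psi x+s'$ with $s'=(1-S)^{-1}G\db s$. By \eqref{Vk},
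\[
	\|s'\|+\|\db s'\|\leq Ce^{-kd}\|s\|.
\]
It follows that $\|s\|\leq C|x|_0$, so $\Pi$ is injective on $V_k(d)$. Moreover, $x-\Pi\Psi x=\Pi s'$ and $\db\Psi x=\db s-\db s'$. Hence, for $k$ large,
\begin{equation}\label{qsmall}
	q_0(x)\leq e^{-kd}|x|_0^2\quad\mbox{for } x\in\Pi V_k(d).
\end{equation}

\medskip
{\em Step 3. Convexity.} Let $\phi(\lambda)$ be the logarithm of the determinant of $q_\lambda$ relative to $|\cdot|_\lambda^2$. The form $q_\lambda$ is an integral of fixed non-negative forms of rank one, with weights which are exponentials of linear functions of $\lambda$. By the Cauchy--Binet formula, its determinant in a fixed basis is an integral of such exponentials against a positive measure. So it is log-convex. The logarithm of the determinant of $|\cdot|_\lambda^2$ is affine in $\lambda$. Thus $\phi$ is convex, and \eqref{qbounds} gives
\[
	\phi(0)\geq2\phi(1)-\phi(2)\geq-3C_1kr .
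\]
On the other hand, by \eqref{qbounds}, \eqref{qsmall} and the min-max principle,
\[
	\phi(0)\leq C_1kr-kd\,\dim V_k(d).
\]
Therefore $\dim V_k(d)\leq4C_1r/d\leq Ck^n\nu/d$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $d\geq1$ and $\varepsilon>0$. Take $Q$ from Proposition~\ref{lower}, then $U$ from Proposition~\ref{upper}, and then $L_k$ on $U$ from Proposition~\ref{lower}. The two bounds give $\cM(u)-\varepsilon\leq C_*/d$. Since $C_*$ is independent of $d$ and $\varepsilon$, we get $\cM(u)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conj}]
By Theorem~\ref{main} the Lee form is exact, so we may assume that $\omega$ is K\"ahler. Let $\varphi\in C^\infty(X,\bR)$ and take $d>1+\sup\varphi-\inf\varphi$. By \eqref{Vk}, $\|\db s\|_\varphi\leq\|s\|_\varphi$ on $V_k(d)$. Propositions~\ref{spec} and \ref{lower} then give
\[
	\cM(u)\leq\int_{X(u_\varphi,0)}u_\varphi^n .
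\]
On a compact K\"ahler manifold, the infimum over $\varphi$ of the right hand side is at most $\Vol\{u\}$, where the volume of a class without K\"ahler currents is zero. This is \cite[Proposition 5.3]{LMMQ}. It does not use the non-vanishing hypothesis of that paper, and it also follows from \cite{To26}. The theorem follows.
\end{proof}

\section{Applications}\label{S5}

For line bundles, Demailly \cite{De85} deduced from the Morse inequality several criteria of Grauert--Riemenschneider type. We get their transcendental versions on LCK manifolds, with the stronger conclusion that the manifold is K\"ahler.

\begin{corollary}\label{GR}
Let $(X,\omega)$ be a compact LCK manifold of dimension $n\geq2$ and let $u$ be a smooth closed real $(1,1)$-form. Each of the following conditions implies that $\omega$ is conformal to a K\"ahler metric and that $\{u\}$ contains a K\"ahler current.
\begin{enumerate}
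\item[(i)] The form $u$ is positive definite at some point and $X(u,1)=\emptyset$. This holds, for example, if $u\geq0$ and $\int_Xu^n>0$.
\item[(ii)] $\int_Xu^n>0$ and $X(u,q)=\emptyset$ for every even $q\geq2$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (i), $\cM(u)=I_0(u;X)>0$. In case (ii), $\cM(u)\geq\int_Xu^n>0$. So Theorem~\ref{conj} applies.
\end{proof}

Finally, Theorem~\ref{main} passes to manifolds which are only dominated by a strict LCK manifold.

\begin{corollary}
Let $\pi:X'\to X$ be a surjective holomorphic map between compact complex manifolds of the same dimension $n\geq2$. If $X'$ carries a strict LCK metric, then $\cM(u)\leq0$ for every smooth closed real $(1,1)$-form $u$ on $X$.
\end{corollary}

\begin{proof}
Outside proper analytic subsets $\pi$ is a finite unramified covering. Hence $\cM(\pi^*u)=\deg\pi\cdot\cM(u)$, and we apply Theorem~\ref{main} on $X'$.
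\end{proof}

\end{document}
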